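\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Rad}{\mathcal{R}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\lan}{\langle\omega\rangle}

\begin{document}
\title{Soliton resolution for equivariant wave maps into arbitrary compact targets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.} In this paper we prove the soliton resolution conjecture, for all times, for equivariant wave maps from $\R^{1+2}$ into any closed Riemannian manifold with an isometric circle action. Every smooth finite energy solution decouples into rescaled harmonic spheres, a radiation term, and a remainder that vanishes in the energy norm as $t$ tends to the final time of existence. Nothing is assumed about the metric, the dimension, the fixed points of the action or the harmonic spheres. The main difficulties are that the solitons may be degenerate and unclassified, and that energy may be stored in long geodesic necks. The new inputs are a rigidity theorem for nonradiative solutions which uses no information on the solitons, and a local energy decay estimate in which the radius plays the role of time.

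\section{Introduction}

We study wave maps $u$ from $\R^{1+2}$ into a closed Riemannian manifold $N$ on which the circle acts by isometries. The map is \emph{equivariant} if rotating the plane by an angle has the same effect as acting by that angle on $N$. The equation is energy critical. Its finite energy steady states, the \emph{solitons}, are equivariant harmonic spheres, and they are the only obstruction to regularity and scattering \cite{Struwe,ST}. For $N=S^2$, solutions which concentrate one soliton were constructed in \cite{KST,RS,RR}, and solutions which concentrate several in \cite{JKr,KP,HK}.

The \emph{soliton resolution conjecture} says that every solution is asymptotically a sum of decoupled solitons and radiation. It has been studied mostly when $N$ is a surface of revolution and the map does not twist, so that the equation is scalar. In that case C\^ote \cite{Cote} and Jia and Kenig \cite{JK} proved the decomposition along one sequence of times, following \cite{CKLS}, and \cite{JK} left open whether it holds for all times. For the round sphere this was settled by Duyckaerts, Kenig, Martel and Merle \cite{DKMM} in the corotational class, and by Jendrej and Lawrie \cite{JL} in all equivariance classes. Without symmetry, and again for spheres, Grinis \cite{Grinis} obtained the decomposition in the interior of the light cone along a sequence, and Duyckaerts, Jia, Kenig and Merle \cite{DJKM} treated blow up with energy close to that of one soliton. Radial semilinear systems in three dimensions are studied in \cite{DR}. To our knowledge, for equivariant maps into a general target the decomposition was not known even along a sequence.

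There are two obstacles. The first concerns collisions. Virial identities show that the kinetic energy inside the light cone tends to zero in time average. To treat all times one must exclude rare bursts of kinetic energy. The arguments of \cite{DKMM,JL} do so by computing the interaction of explicit, nondegenerate solitons. For a general target the solitons are unknown, they may be unstable or degenerate, and their interactions may vanish.

The second obstacle appears when the fixed points of the action are not isolated. On an interval $\lambda<r<R$ between two solitons, the map may run along a geodesic of the fixed set with speed $a$ in the variable $\log r$. Such a neck has energy of order $a^2\log(R/\lambda)$. The virial identity bounds $a^2$ by the mean kinetic energy, so $a\to0$, but it says nothing about the logarithm. For spheres one can use Noether's conservation laws at this point \cite{Grinis}. A general target has none to offer.

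We deal with the first obstacle as follows. Any rescaled limit of the solution is nonradiative. We show that a nonradiative solution decays like $r^{-3/4}$ at spatial infinity. The convexity in time of $\int(t-\sqrt{t^2-r^2})\,e\,rdr$, where $e$ is the energy density, then forces the virial to have both signs. Hence the limit is static. For the second obstacle we solve the equation in the radial direction, and find special times at which the solution is static at every radius $r$ up to a power of $r$. A power beats the logarithm, so the necks carry no energy at those times. Sard's theorem then transfers this to all times.

Several ideas come from earlier work. The estimates along null rays are those of \cite{CT,STZ}. The reduction to nonradiative solutions is the strategy of \cite{DKM}. That a resonant tail of a nonradiative solution should force infinite energy was observed in \cite{CDKM}. The convexity formula is a form of the self similar energy identity of Grillakis and Tao, see \cite[Section 3]{ST}. Maximal functions are used to choose times in \cite{JK}.

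We now state the results. By \cite{MS} we may assume that $N\subset\R^d$ isometrically and that the action is $e^{\theta J}$, with $J$ skew symmetric and $e^{2\pi J}=I$. Thus $|J|=\sqrt{-J^2}$ has integer eigenvalues. Replacing $J$ by $kJ$ gives the $k$-equivariant class. The fixed set is $Z=N\cap\ker J$. Write $u(t,re^{i\theta})=e^{\theta J}\psi(t,r)$ and let $A$ be the second fundamental form of $N$. The equation is
\begin{equation}\label{eq}
\psi_{tt}-\psi_{rr}-\frac{\psi_r}{r}-\frac{J^2\psi}{r^2}=A(\psi)(\psi_t,\psi_t)-A(\psi)(\psi_r,\psi_r)-\frac{A(\psi)(J\psi,J\psi)}{r^2}.
\end{equation}
We call $\psi$ smooth if $u$ is. Set
\[
D\psi=(\psi_t,\psi_r,J\psi/r),\qquad e=\tfrac12|D\psi|^2,\qquad \E(t;a,b)=\int_a^b e(t,r)\,rdr .
\]
The energy $E=\E(t;0,\infty)$ is conserved. A \emph{soliton} is a static solution $Q$ with $0<\E(Q)<\infty$.

\begin{theorem}\label{main}
Let $\psi$ be a smooth finite energy solution of \eqref{eq} on $[0,T_+)$. There exist $E_*\ge0$ and a radiation term $\Rad(t)$ with the following property. Every sequence $t_n\uparrow T_+$ has a subsequence for which there are solitons $Q_1,\dots,Q_K$, $K\geq0$, with $\sum_j\E(Q_j)=E_*$, and scales $\lambda_{1n}\ll\dots\ll\lambda_{Kn}$, such that
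\[
\Big\|D\psi(t_n)-\sum_{j=1}^KD\big[Q_j(\cdot/\lambda_{jn})\big]-\Rad(t_n)\Big\|_{L^2(rdr)}\to0 .
\]
(1) (Global case) If $T_+=\infty$, then $\lambda_{Kn}\ll t_n$ and
\[
\Rad(t,r)=r^{-1/2}\big(O(t)G(t-r),\,-O(t)G(t-r),\,0\big),
\]
where $G\in L^2(\R;\R^{\dim N})$, and $O(t):\R^{\dim N}\to T_{\psi(t,t)}N$ is an orthonormal frame which is parallel along the ray $r=t$.

\noindent(2) (Blow up case) If $T_+<\infty$, then $\lambda_{Kn}\ll T_+-t_n$, and $\Rad\in L^2(rdr)$ does not depend on $t$.
\end{theorem}

\noindent{\it Remark.} Since the sequence is arbitrary, the distance from $D\psi(t)-\Rad(t)$ to the set of decoupled sums of solitons of total energy $E_*$ tends to zero as $t\uparrow T_+$. One cannot expect the same $Q_j$ for all sequences, in view of the nonuniqueness of bubbling found in \cite{EM}. If all solitons have the same energy, $K$ is independent of the sequence. This is so for $N=S^2$, where the theorem extends \cite{JL} to maps whose azimuthal angle depends on $(t,r)$. The proof shows that $Q_j(\infty)$ and $Q_{j+1}(0)$ lie in the same component of $Z$, so they agree if $Z$ is discrete. We do not prove that they agree in general, and we do not treat maps without symmetry.

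\medskip
The rigidity statement behind Theorem \ref{main} says that solitons never collide elastically, whatever the target.

\begin{theorem}\label{rigid}
Let $\psi$ be a smooth finite energy solution of \eqref{eq} on $\R$. If $\E(t;|t|-s,\infty)\to0$ as $t\to\pm\infty$ for every $s>0$, then $\psi$ is static.
\end{theorem}

The paper is organized as follows. In Section 2 we describe the solution near the light cone. In Section 3 we show that all rescaled limits are static. In Section 4 we prove Theorem \ref{main}, assuming a proposition on the choice of times, which is proved in Section 5. The Appendix contains two linear lemmas and a fact about harmonic spheres.

\section{Asymptotics near the light cone}

In the blow up case we reverse and rescale time, so that $\psi$ is defined for $0<t\le1$, and we put $t_\infty=0$. In the global case we put $t_\infty=\infty$. In both cases we study $t\to t_\infty$. Implicit constants depend on $N$, $J$ and $E$, unless we say otherwise. We extend $A$ to a smooth compactly supported map on $\R^d$.

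\subsection{The equation along null rays}
Since $A$ is normal to $N$, equation \eqref{eq} gives
\begin{equation}\label{laws}
\partial_t(re)=\partial_r(r\psi_t\cdot\psi_r),\qquad \partial_t(r^2\psi_t\cdot\psi_r)=\partial_r\Pi-r|\psi_t|^2,
\end{equation}
where $\Pi=\frac12(r^2|\psi_t|^2+r^2|\psi_r|^2-|J\psi|^2)$. Define
\[
P=\sqrt r(\psi_t+\psi_r),\qquad M=\sqrt r(\psi_t-\psi_r),\qquad V=J\psi/\sqrt r .
\]
Then $|V|\lesssim r^{-1/2}$. With $S=r^{-1/2}\big(A(\psi)(P,M)-A(\psi)(V,V)\big)$ we have
\begin{equation}\label{sys}
(\partial_t-\partial_r)P=\frac{-M+2JV}{2r}+S,\qquad(\partial_t+\partial_r)M=\frac{P+2JV}{2r}+S .
\end{equation}
The vectors $P,M$ are tangent and $S$ is normal, so
\begin{equation}\label{squares}
(\partial_t-\partial_r)|P|^2=\frac{P\cdot(2JV-M)}{r},\qquad(\partial_t+\partial_r)|M|^2=\frac{M\cdot(2JV+P)}{r}.
\end{equation}
We also use the coordinates $s=t-r$ and $v=t+r$. The \emph{outgoing} rays are the lines of constant $s$, and the \emph{incoming} rays are the lines of constant $v$. By \eqref{squares} and the definition of $V$,
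\begin{equation}\label{transport}
\big|\partial_s|P|\big|+\big|\partial_s|V|\big|\lesssim\frac{|M|+|V|}{r},\qquad\big|\partial_v|M|\big|+\big|\partial_v|V|\big|\lesssim\frac{|P|+|V|}{r}.
\end{equation}
The first identity in \eqref{laws} gives the flux bounds
\begin{equation}\label{flux}
\int_{\rm outgoing}(|P|^2+|V|^2)\,dt\le2E,\qquad\int_{\rm incoming}(|M|^2+|V|^2)\,dt\le2E .
\end{equation}
For a segment which starts at $(t,r)$ and ends at radius $3r/2$, one can replace $E$ by $\E(t;r,2r)$. Also $|J\psi(t,r)|^2\lesssim\E(t;r/2,2r)$, by the Sobolev inequality.

By \eqref{transport} and \eqref{flux}, $|P|$ has a limit $p(v)$ along each incoming ray as $t\downarrow0$. Likewise $|M|$ has a limit $m(s)$ at the future end of each outgoing ray. We extend $p$ and $m$ by zero. They lie in $L^2(\R)$ by Fatou's lemma, and
\begin{equation}\label{point}
|P(t,r)|\le p(t+r)+Cr^{-1/2},\qquad|M(t,r)|\le m(t-r)+Cr^{-1/2}.
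\end{equation}
Let $\mu$ be the finite measure on $\R$ with density $p^2+m^2$. Note that $\mu([t/2,2t])\to0$ as $t\to t_\infty$.

\subsection{The self similar region}
Write $Y=|P|+|V|$, as a function of $(s,v)$.

\begin{lemma}\label{volterra}
Let $0<\gamma<1$, $v_0>0$ and $s_0,s_1\in[-v_0,(1-\gamma)v_0]$. If $t_\infty=0$, assume $0\le s_0\le s_1$. Let $I$ be the interval between $s_0$ and $s_1$, and set
\[
X(s)=\int_{v\ge v_0}Y(s,v)\frac{dv}v,\qquad\xi=X(s_0)+v_0^{-1/2}\|m\|_{L^2(I)} .
\]
Then for $s\in I$ and $v\ge v_0$, with constants depending on $\gamma$,
\[
X(s)\lesssim\xi,\qquad|M|(s,v)\lesssim m(s)+\xi,\qquad Y(s,v)\lesssim Y(s_0,v)+\xi .
\]
\end{lemma}

\begin{proof}
In this region $r\approx v$. By \eqref{transport}, $|M|(s,v)\le m(s)+CX(s)$. Gronwall's inequality along incoming rays gives
\[
Y(s,v)\lesssim Y(s_0,v)+\frac1v\Big|\int_{s_0}^s(m+X)\,ds'\Big| .
\]
Integrate against $dv/v$ and apply Gronwall's inequality in $s$. This gives $X\lesssim\xi$, and the other two bounds follow.
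\end{proof}

Take $v_0=t$ and $s_1=(1-\gamma)t$. The lemma gives
\[
\E(t;\gamma t,t-s_0)\lesssim\|m\|^2_{L^2(s_0,t)}+tX(s_0)^2+\int_t^{2t}Y(s_0,v)^2dv .
\]
Since $Y(s_0,\cdot)\in L^2$, the last two terms tend to zero as $t\to t_\infty$. Hence for every $\gamma\in(0,1)$,
\begin{equation}\label{selfsim}
\begin{aligned}
&\lim_{t\to0}\E(t;\gamma t,t)=0&&\text{(blow up case)},\\
&\lim_{s_0\to\infty}\limsup_{t\to\infty}\E(t;\gamma t,t-s_0)=0&&\text{(global case)}.
\end{aligned}
\end{equation}
The function $\E(t;0,t-s_0)$ is monotone in $t$. So the limit
\[
E_*=\lim_{t\to t_\infty}\E(t;0,t/2)
\]
exists.

\subsection{The radiation}
\begin{lemma}\label{radiation}
There is $\Rad$ as in Theorem \ref{main} such that $D\psi(t)1_{r>t/2}-\Rad(t)\to0$ in $L^2(rdr)$ as $t\to t_\infty$.
\end{lemma}

\begin{proof}
{\it Blow up case.} By \eqref{sys}, \eqref{flux} and \eqref{point}, the vectors $P$ and $M$ converge along their rays as $t\downarrow0$, and $\psi$ converges locally uniformly in $r>0$. By \eqref{point} and dominated convergence, $D\psi(t)$ tends to some $\Rad\in L^2(rdr)$ in $L^2_{\rm loc}(0,\infty)$. The energy in $r>R$ is uniformly small for large $R$, by finite speed of propagation. For $\eta>0$ and $t'<t$ we have $\E(t;t+\eta,\delta)\le\E(t';t'+\eta,\delta+t)$. Letting $t'\to0$ and then $\eta\to0$ gives $\E(t;t,\delta)\le\frac12\int_0^{\delta+t}|\Rad|^2rdr$. Together with \eqref{selfsim} this proves the claim.

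{\it Global case.} For large $s_0$, the energy in $r>t+s_0$ is small by finite speed of propagation, and the energy in $t/2<r<t-s_0$ is small by \eqref{selfsim}. It remains to treat $|s|\le s_0$, where we let constants depend on $s_0$. There $P,V\to0$ in $L^2(ds)$ by \eqref{point}.

Extend the frame $O$ from the ray $s=0$ by parallel transport along incoming rays. The extended frame differs from $O(t)$ by $O(t^{-1/2})$. Its connection form in the $v$ direction vanishes at $s=0$. The $s$ derivative of this form is a curvature term of size $|P||M|/r$. So the form is $O(v^{-1}p(v)+v^{-3/2})$, which is integrable in $v$. By \eqref{sys}, the covariant derivative of $M$ in the $v$ direction is $O(Y/r)$, which is also integrable. Therefore the components of $M$ in the frame converge to a limit $2G(s)$, with $2|G|=m$. By \eqref{point} they converge in $L^2(|s|\le s_0)$.
\end{proof}

\section{Asymptotics at the scale of a soliton}

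Consider smooth solutions $\psi_n$ of energy at most $E$, on time intervals which exhaust $\R$. Assume that
\begin{equation}\label{hyp}
\psi_n\text{ satisfies \eqref{point} with functions }p_n,m_n\to0\text{ in }L^2_{\rm loc}(\R).
\end{equation}
This holds for $\psi_n(t,r)=\psi(t_n+\lambda_nt,\lambda_nr)$ whenever $t_n\to t_\infty$ and $\lambda_n\ll t_n$. By \eqref{sys}, a subsequence of $\psi_n$ converges locally uniformly in $r>0$. In this section $\psi$ denotes the limit.

\begin{lemma}\label{compact}
The limit is a locally Lipschitz solution in $r>0$, with $|P|+|M|\lesssim r^{-1/2}$. Moreover $M_n\to M$ in $L^2_{\rm loc}$ on every line which is not an outgoing ray, and $P_n\to P$ in $L^2_{\rm loc}$ on every line which is not an incoming ray.
\end{lemma}

\begin{proof}
The product $p_n(t+r)m_n(t-r)$ tends to zero in $L^2_{\rm loc}$. So the right sides of \eqref{sys} are bounded in $L^2_{\rm loc}$. By the div-curl lemma \cite{Murat}, $P_n\otimes M_n\rightharpoonup P\otimes M$. Hence $\psi$ solves \eqref{sys} and \eqref{squares}, and the pointwise bound follows from \eqref{hyp}.

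Let $\nu$ be a weak limit of $|M_n|^2-|M|^2$. Then $0\le\nu\lesssim1/r$. By \eqref{squares}, $\nu$ is constant along outgoing rays, so $\nu=0$. Thus $M_n-M\to0$ in $L^2_{\rm loc}$. Its derivative along outgoing rays is bounded in $L^2_{\rm loc}$, so its traces on transversal lines also tend to zero. The argument for $P_n$ is symmetric.
\end{proof}

In particular $\psi$ has energy at most $E$ at each time, and it satisfies \eqref{flux} and Lemma \ref{volterra} with $m=0$.

\begin{theorem}\label{static}
The limit $\psi$ is static.
\end{theorem}

Theorem \ref{rigid} follows. Indeed its hypothesis says that $|M|$ and $|P|$ tend to zero at the far ends of almost all their rays, so the constant sequence satisfies \eqref{hyp}.

\begin{proof}
{\it Step 1: pointwise bounds.} Let $a=r|\psi_t|+r|\psi_r|+|J\psi|$, and set
\[
x(R)=R^{1/2}\int_R^\infty\big[(|P|+|V|)(r,r)+(|M|+|V|)(-r,r)\big]\frac{dr}{r},\qquad x_j=x(2^j),
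\]
where the arguments are $(t,r)$. By \eqref{flux} and Young's inequality, $\sum_jx_j^2\lesssim1$. Also $x(R)\lesssim x_j$ for $2^j\le R\le2^{j+1}$.

Let $0\le t\le4r$. Lemma \ref{volterra}, with $s_0=0$ and $v_0=t+r$, bounds $X(t-r)$ and $|M(t,r)|$ by $Cr^{-1/2}x(r/2)$. The same bound holds for $|V(t,r)|$, by \eqref{transport} and averaging along the outgoing ray. By time reversal it holds for $|P(0,r)|$. Integrating along incoming rays, it then holds for $|P(t,r)|$. So $a\lesssim x(r/2)$ for $|t|\le4r$.

Next, \eqref{transport} and Gronwall's inequality in $r$ give
\[
\sup_{|t|\le\tau}a(t,r)\lesssim(R/r)^C\sup_{|t|\le\tau+R}a(t,R),\qquad r\le R.
\]
We conclude that almost everywhere
\begin{equation}\label{abound}
a(t,r)\lesssim(R/r)^Cx(R/2),\qquad R=\max(r,|t|).
\end{equation}

{\it Step 2: an almost conserved integral.} Define
\[
\beta[\psi](r)=\int_0^\pi\cos(\varphi|J|)\,(r\psi_r-t\psi_t)\big|_{t=r\cos\varphi}\,d\varphi\ \in\R^d .
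\]
Let $f$ be the right side of \eqref{eq}. At fixed $\varphi$, the equation gives
\[
\frac d{dr}\Big[(r\psi_r-t\psi_t)(r\cos\varphi,r)\Big]=\frac1r(\partial_\varphi^2+|J|^2)\big[\psi(r\cos\varphi,r)\big]-rf .
\]
Integrating by parts in $\varphi$, we get
\[
\beta'(r)=-r\int_0^\pi\cos(\varphi|J|)f(r\cos\varphi,r)\,d\varphi .
\]
For Lipschitz $\psi$ this is justified by mollifying in $t$.

Write $x=x(r/2)$. The action is linear in normal coordinates at a fixed point, so $\dist(y,Z)\lesssim|Jy|$ on $N$. Hence there is $q\in Z$ with $|\psi(t,r)-q|\lesssim x$ for $|t|\le r$. The splitting $\R^d=T_qN\oplus(T_qN)^\perp$ commutes with $\cos(\varphi|J|)$. The vector $r\psi_r-t\psi_t$ is tangent at $\psi$, and $f$ is normal at $\psi$. So the tangential and normal parts of $\beta$ at $q$ are $O(x)$ and $O(x^2)$, while those of $r\beta'$ are $O(x^3)$ and $O(x^2)$. Thus $|\beta\cdot\beta'|\lesssim x^4/r$. Since $\beta\to0$ at infinity,
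\begin{equation}\label{beta}
|\beta(r)|^2\lesssim\sum_{i\ge j-1}x_i^4\qquad\text{for }r\ge2^j .
\end{equation}

{\it Step 3: decay.} For $j\ge0$ let
\[
b_j=\sup_{i\ge0}\,\min\big(1,2^{-3(j-i)/4}\big)\,x_i .
\]
Then $b_j\to0$. We may assume that $b_j>0$, and we claim that $x_j/b_j\to0$. Let $y_j$ be the projection of $\psi(0,2^j)$ onto $\ker J$, and put
\[
w_j(t,r)=b_j^{-1}\big(\psi(2^jt,2^jr)-y_j\big).
\]
By \eqref{abound}, any subsequence has a further subsequence converging locally uniformly to some $w$ with
\begin{equation}\label{wbound}
r|w_t|+r|w_r|+|Jw|\lesssim(R/r)^C\max(1,R^{-3/4}),\qquad R=\max(r,|t|).
\end{equation}
The right side of \eqref{eq} is quadratic and $b_j\to0$. So $w$ solves the linear equation
\begin{equation}\label{lin}
w_{tt}-w_{rr}-w_r/r-J^2w/r^2=0 .
\end{equation}
By \eqref{beta}, $|\beta[w_j]|^2\lesssim\sum_{i\ge j-1}x_i^2\to0$ on $r\geq 1$. Hence $\beta[w]=0$ there, and Lemma \ref{liouville} gives $Dw=0$.

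The identities \eqref{squares} are homogeneous, so they hold for $w_j$. The proof of Lemma \ref{compact} therefore shows that the quantities $P,M,V$ of $w_j$ tend to zero in $L^2_{\rm loc}$ on the rays which occur in the definition of $x$. On these rays they are $O(r^{-1/2})$ for $r\ge1$, uniformly in $j$. The claim follows.

Choose $j_0$ with $x_i\le b_i/2$ for $i\ge j_0$. We have $\min(1,2^{-3(j-i)/4})\,b_i\le b_j$. So the terms with $i\ge j_0$ in the definition of $b_j$ are at most $b_j/2$. It follows that $b_j\lesssim2^{-3j/4}$. From here on constants may depend on $\psi$. By \eqref{abound},
\begin{equation}\label{decay}
a(t,r)\lesssim(R/r)^CR^{-3/4}\qquad\text{for }R=\max(r,|t|)\ge2 .
\end{equation}
The same holds for any other choice of the origin of time. In particular the virial $\mathcal V(t)=\int_0^\infty r^2\psi_t\cdot\psi_r\,dr$ converges absolutely.

{\it Step 4: the virial vanishes.} Let $\chi$ be smooth and nonnegative, equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. Put $\varrho=\sqrt{t^2-r^2}$ and $h=\chi(r/t)(t-\varrho)$. For a smooth solution define
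\[
H(t)=\frac d{dt}\int h\,e\,rdr=\int(h_te-h_r\psi_t\cdot\psi_r)\,rdr .
\]
By \eqref{laws},
\[
H'=\int\big[h_{tt}\,re-2h_{tr}\,r\psi_t\cdot\psi_r+\partial_r(h_r/r)\,\Pi+h_r|\psi_t|^2\big]dr .
\]
For $r\le t/4$ we have $h_{tt}=r^2/\varrho^3$, $h_{tr}=-tr/\varrho^3$, $h_r=r/\varrho$ and $\partial_r(h_r/r)=r/\varrho^3$. There the integrand equals $r\varrho^{-3}|t\psi_t+r\psi_r|^2\ge0$. Therefore
\[
H'(t)\ge-Ct^{-1}\E(t;t/4,t/2).
\]

Apply this to $\psi_n$, with $h(t+R,r)$ in place of $h$, and integrate over $0\le t\le T$. The weights $h_t,h_r$ vanish at $r=0$, so energy which concentrates on the axis does not contribute to $H$. By Lemma \ref{compact} the inequality passes to the limit $n\to\infty$. With \eqref{decay} it gives
\[
H_R(0)\le H_R(T)+CR^{-3/2}
\]
for the corresponding quantity $H_R$ of $\psi$. For every $\gamma>0$ we have $|H_R(T)|\lesssim\gamma+\E(T;\gamma T,T+R)$. So $H_R(T)\to0$ as $T\to\infty$, by \eqref{decay}. On the other hand, expanding the weights and using \eqref{decay} again,
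\[
H_R(0)=-\frac{\mathcal V(0)}R+O\Big(\int\min\Big(\frac{r^2}{R^2},\frac rR\Big)e(0,r)\,rdr\Big)=-\frac{\mathcal V(0)}R+O(R^{-3/2}).
\]
Letting $R\to\infty$ gives $\mathcal V(0)\ge0$. Time reversal gives $\mathcal V(0)\le0$. The origin of time is arbitrary, so $\mathcal V\equiv0$.

Finally, multiply the second identity in \eqref{laws} for $\psi_n$ by $\chi(r/R)$, and integrate over $r>0$ and $t_1<t<t_2$. Let $n\to\infty$, using Fatou's lemma, and then let $R\to\infty$. We obtain
\[
\int_{t_1}^{t_2}\int_0^\infty|\psi_t|^2\,rdrdt\le\mathcal V(t_1)-\mathcal V(t_2)=0 .\qedhere
\]
\end{proof}

\section{Proof of the main theorem}

We return to the solution $\psi$ of Section 2. For a static solution $Q$, possibly of infinite energy, $\Pi$ is a constant by \eqref{laws}. It vanishes if the energy is finite. For an interval $I$ we write
\[
d_I(\psi(t),Q)=\sup_I|\psi(t)-Q|+\|D\psi(t)-DQ\|_{L^2(I,\,rdr)} .
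\]
The proof of the following proposition is postponed to Section 5.

\begin{proposition}\label{times}
There is $c>0$ such that, for $\delta$ small and $T$ close enough to $t_\infty$ (depending on $\delta$), there is $\bar t\in[T/2,2T]$ with the following property. For every $r\le\delta^2T$ there is a static solution $Q$, with $|\Pi(Q)|\lesssim1$, such that
\[
d_{[r/8,r]}(\psi(\bar t),Q)\le(r/T)^c .
\]
\end{proposition}

At such times the necks carry little energy.

\begin{lemma}\label{neck}
There is $\varepsilon_1>0$ with the following property. Let $\psi(t)$ have energy at most $E$, and let $0\le\Delta\le1$. Suppose that for each $r\le b$ there is a static $Q$ with $|\Pi(Q)|\lesssim1$ and $d_{[r/8,r]}(\psi(t),Q)\le\Delta\,(r/b)^c$. Let $0\le64a_1\le a_2\le b$, and suppose that $\E(t;r/2,2r)\le\varepsilon_1^2$ for $r\in[a_1,a_2]$. Then
\[
\E(t;a_1,a_2)\lesssim\Delta+\E(t;a_1,8a_1)+\E(t;a_2/8,a_2).
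\]
\end{lemma}

\begin{proof}
It suffices to treat $a_1>0$. We use the variable $\sigma=\log r$, and primes denote $\partial_\sigma$. Let $r_j=2^{-j}a_2$ and $\Delta_j=\Delta2^{-cj}$. Let $Q_j$ be the static solution attached to $r_j$. Comparing on overlapping intervals gives $|\Pi(Q_j)-\Pi(Q_{j+1})|\lesssim\Delta_j$. Also $\Pi(Q_j)\to0$, since $\psi(t)$ has finite energy. Hence $|\Pi(Q_j)|\lesssim\Delta_j$.

Take a dyadic partition of unity with $\kappa_j$ supported in $(r_j/4,r_j)$. Let $\kappa$ be the sum of the $\kappa_j$ with $j\ge0$ and $r_j/4\ge a_1$. The bound on $\Pi(Q_j)$ gives
\[
\int\kappa\,(|\psi'|^2+r^2|\psi_t|^2)\,d\sigma\le\int\kappa|J\psi|^2d\sigma+C\Delta .
\]
Next pair the equation $Q_j''+J^2Q_j=A(Q_j',Q_j')+A(JQ_j,JQ_j)$ with $\kappa_jJ^2Q_j$ and integrate by parts. Replace $Q_j$ by $\psi(t)$, at a cost $O(\Delta_j)$, and sum in $j$. Since $|J\psi|\lesssim\varepsilon_1$, we get
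\[
\int\kappa|J^2\psi|^2d\sigma\lesssim\varepsilon_1\int\kappa(|\psi'|^2+|J\psi|^2)\,d\sigma+\int|\kappa'||J\psi||\psi'|\,d\sigma+\Delta .
\]
Now $|J\psi|\le|J^2\psi|$, and $\kappa=1$ on $[8a_1,a_2/8]$. For small $\varepsilon_1$ the two inequalities give the lemma.
\end{proof}

The lemma applies with $\Delta=0$ to a soliton. It shows that every soliton has energy more than $\varepsilon_1^2$ on some interval $[r/2,2r]$.

\medskip
\noindent{\it Proof of Theorem \ref{main}.}
{\it Step 1: extraction of solitons.} Let $t_n\to t_\infty$, and consider $\psi(t_n)$ on $r\le t_n/4$. By Lemma \ref{compact} and Theorem \ref{static}, its rescalings by any $\lambda_n\ll t_n$ have a subsequence which converges to a static solution, strongly in energy on compact subsets of $(0,\infty)$. By \eqref{selfsim} there is no energy at scales $\lambda_n\approx t_n$.

We extract nontrivial limits at mutually separated scales, one after another. Each has energy more than $\varepsilon_1^2$, so the process stops. Along a subsequence we obtain solitons $Q_1,\dots,Q_K$, with $K\le E/\varepsilon_1^2$, and scales $\lambda_{1n}\ll\dots\ll\lambda_{Kn}\ll t_n$, such that
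\begin{equation}\label{extract}
\lim_{\Lambda\to\infty}\limsup_{n\to\infty}\ \sup\Big\{\E(t_n;r/2,2r):\ r\le t_n/4,\ r\notin\bigcup_j[\lambda_{jn}/\Lambda,\Lambda\lambda_{jn}]\Big\}=0 .
\end{equation}
Let $\Sigma=\sum_j\E(Q_j)$. Then $\Sigma\le E_*$. If $\Sigma=E_*$, the energy in $r\le t_n/2$ outside the intervals in \eqref{extract} tends to zero as $n\to\infty$ and then $\Lambda\to\infty$. The decomposition then follows from Lemma \ref{radiation}. So it remains to prove that $\Sigma=E_*$ for every sequence.

{\it Step 2: one good sequence.} Take $\delta_n\to0$ and then $T_n\to t_\infty$ so fast that Proposition \ref{times} applies, and that $\E(\bar t_n;\delta_n^3T_n,\bar t_n/2)\to0$. We apply Lemma \ref{neck}, with $b=\delta_n^2T_n$ and $\Delta=\delta_n^{2c}$, to each interval of $(0,b)$ left over in \eqref{extract}. This shows that $\Sigma=E_*$ along a subsequence of $\bar t_n$.

{\it Step 3: sequences of solitons.} Solitons satisfy $r|Q_r|=|JQ|\lesssim1$, so their rescalings are precompact in $C^1_{\rm loc}(0,\infty)$. Hence the extraction of Step 1 applies to any sequence of solitons of energy at most $E$, and by Lemma \ref{neck} no energy is lost. This has two consequences.

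First, the set $\mathcal S$ of all finite sums $\sum_j\E(Q_j)\le E$ is closed.

For the second, fix a continuous nondecreasing $\phi$ with $\phi=0$ on $[0,1]$ and $\phi=1$ on $[2,\infty)$. Let
\[
B_\eta(t)=\int_0^{t/4}\phi\big(\eta^{-1}\E(t;r/2,2r)\big)\,e(t,r)\,rdr ,
\]
and define $B_\eta[Q]$ in the same way, integrating over $(0,\infty)$. By \eqref{extract}, for fixed $\eta$,
\begin{equation}\label{Beta}
B_\eta(t_n)\to\sum_jB_\eta[Q_j],
\end{equation}
and the same holds for sequences of solitons. For each $Q$ we have $B_\eta[Q]\uparrow\E(Q)$ as $\eta\downarrow0$. This convergence is uniform over solitons of energy at most $E$. Indeed, let $Q^n$ be such solitons and $\eta_n\to0$. After extraction,
\[
\liminf B_{\eta_n}[Q^n]\ge\sup_\eta\sum_jB_\eta[Q_j]=\sum_j\E(Q_j)=\lim\E(Q^n).
\]

{\it Step 4: all sequences.} Suppose that $\Sigma<E_*$ for some sequence, and let $\Sigma<y<E_*$. Fix a small $\eta$. By \eqref{Beta}, eventually $B_\eta<y$ along this sequence, and $B_\eta>y$ along the sequence of Step 2. As $B_\eta$ is continuous, there is a third sequence tending to $t_\infty$ on which $B_\eta=y$. Its solitons satisfy $\sum_jB_\eta[Q_j]=y$. Letting $\eta\to0$ and using Step 3, we find $y\in\mathcal S$. Thus $\mathcal S$ contains the interval $(\Sigma,E_*)$, which contradicts Lemma \ref{sard}.\qed

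\section{The choice of times}

We fix a small $\varepsilon>0$ below, and call a point $(t,r)$ \emph{quiet} if $\E(t;r/2,2r)\le\varepsilon^2$. The next lemma says that if a wide range of radii stays quiet and there is little radiation, then the solution is nearly static at the inner end of this range. The conclusion extends some way inside the quiet range's inner boundary, where solitons may be present.

\begin{lemma}\label{slow}
There are $\varepsilon,c_1,\gamma_0\in(0,1)$, depending only on $N,J,E$, with the following property. Let $\gamma\le\gamma_0$ and $\tau\le\gamma t_*/100$, with $t_*\le1/2$ in the blow up case. Put $\rho=\gamma\tau$. Suppose that
\[
\mu([t_*-10\tau,t_*+10\tau])\le\gamma^{10},
\]
and that all points with $|t-t_*|\le5\tau$ and $\rho\le r\le\tau$ are quiet. Then for each $t'$ with $|t'-t_*|\le\tau$ there is a static solution $Q$, with $|\Pi(Q)|\lesssim1$, such that
\[
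d_{[\gamma^{c_1}\rho,\,\rho]}(\psi(t),Q)\le\gamma^{c_1}\qquad\text{for }|t-t'|\le\rho .
\]
\end{lemma}

\begin{proof}
Translate and rescale so that $t_*=0$ and $\tau=1$. Then $p$ and $m$ have norm at most $\gamma^5$ in $L^2(-10,10)$.

{\it Step 1: regularity at $r=1$.} We claim that for $0<h\le\frac14$,
\begin{equation}\label{holder}
\|(P,M)(\cdot+h,1)-(P,M)(\cdot,1)\|_{L^2(-5,5)}\lesssim(h+\gamma)^{1/3}.
\end{equation}
By symmetry it suffices to treat $M$. Let $\Delta f=f(s+h,v)-f(s,v)$, and put
\[
\bar P=p(v)+r^{-1/2},\qquad\bar M=m(s)+m(s+h)+r^{-1/2}.
\]
By \eqref{sys} and \eqref{point}, $|\partial_sP|\lesssim r^{-1/2}\bar P\,(|M|+|V|)$. Using \eqref{flux} we obtain, for $r\ge1$,
\[
|\Delta P|\lesssim h^{1/2}r^{-1/2}\bar P,\qquad|\Delta\psi|+\sqrt r\,|\Delta V|\lesssim h^{1/2}r^{-1/2}.
\]
Hence \eqref{sys} gives
\[
|\partial_v\Delta M|\lesssim r^{-1/2}|P||\Delta M|+h^{1/2}r^{-1}\bar P\bar M .
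\]
Integrate along the outgoing ray from $r=R:=(h+\gamma)^{-1}$ back to $r=1$. By \eqref{flux}, $\int_1^Rr^{-1/2}|P|\,dr\lesssim\sqrt{\log R}$. At $r=R$ we use $|\Delta M|\lesssim\bar M$. Gronwall's inequality yields
\[
|\Delta M|\big|_{r=1}\lesssim e^{C\sqrt{\log R}}\big(m(s)+m(s+h)+(h+\gamma)^{1/2}\big).
\]
A shift of $v$ by $h$ changes $M$ by $O(h^{1/2}\bar M)$, again by \eqref{sys} and \eqref{flux}. This proves \eqref{holder}.

{\it Step 2: propagation from $r=1$ to $r=\gamma$.} We use the norms $\|\cdot\|_r$, the intervals $I_r=[-2-r,2+r]$ and the extension operator $\mathfrak E$ of Lemma \ref{norms}. Let $\gamma\le r\le1$ and $t\in I_r$. Integrate \eqref{transport} along the rays through $(t,r)$. Up to radius $1$ we use the local form of \eqref{flux} and quietness, and beyond radius $1$ we use \eqref{flux} itself. With $\kappa=\varepsilon+\sqrt r$, this gives
\[
|P|\le p(t+r)+C\kappa r^{-1/2},\qquad|M|\le m(t-r)+C\kappa r^{-1/2},\qquad|V|\lesssim\kappa r^{-1/2}.
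\]
So we can choose $P^\flat$ and $M^\flat$ of size $O(\kappa r^{-1/2})$ with $|P-P^\flat|\le p(t+r)$ and $|M-M^\flat|\le m(t-r)$. Let $S^\flat$ be defined like $S$, with $P^\flat,M^\flat$ in place of $P,M$. Then $S^\sharp=S-S^\flat$ satisfies
\[
|S^\sharp|\lesssim\frac{p+m}r+\frac{pm}{\sqrt r},\qquad\text{so}\qquad\int_\gamma^1\|S^\sharp(\cdot,r)\|_{L^2(I_r)}\,dr\lesssim\gamma^4 .
\]

Let $y$ solve the linear problem \eqref{sideways} with source $\mathfrak ES^\flat+1_{I_r}S^\sharp$. As data at $r=1$ we take $(\psi,\psi_r)$, multiplied by a cutoff which equals $1$ on $I_1$ and is supported in $(-4,4)$. By finite speed of propagation, $y=\psi$ for $t\in I_r$. Let $\mathcal X(r)$ be the norm of $y$ defined in Lemma \ref{norms}. Since $\frac13>\frac14$, \eqref{holder} and \eqref{dyadic} give $\mathcal X(1)\lesssim1$. We have $\|f\|_r\lesssim(r/\gamma)^{1/4}\|f\|_{L^2}$ for all $f$. So Lemma \ref{norms}(ii) gives
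\[
\|\mathfrak ES^\flat\|_r\lesssim\frac\kappa r\big(\mathcal X(r)+r^{L-1/2}+(r/\gamma)^{1/4}\gamma^5\big)\lesssim\frac\kappa r\big(\mathcal X(r)+r^{1/2}\big).
\]
By Lemma \ref{norms}(i),
\[
r^{-1/4}\mathcal X(r)\lesssim1+\int_r^1(\varepsilon+\sqrt{r'})\,r'^{-1/4}\mathcal X(r')\,\frac{dr'}{r'} .
\]
Therefore $\mathcal X(\gamma)\lesssim\gamma^{1/4-C\varepsilon}$. We now fix $\varepsilon$ so that $\mathcal X(\gamma)\lesssim\gamma^{1/5}$.

{\it Step 3: the data at $r=\rho$ are nearly constant.} Rescale again, so that $\rho=1$. Step 2 says that, for $|t|\le2/\gamma$, the pair $(\psi_t,\psi_r)(\cdot,1)$ agrees with a function $f$ on $\R$ such that
\[
\|\min(1,|\omega|)^L\hat f\|_{L^2}\lesssim\gamma^{1/5}.
\]
Let $\nu=1/(5L+5)$ and $h=\gamma^{-\nu}$. Let $\zeta_h$ be a mollifier supported in $[-h,h]$ whose moments of orders $1,\dots,L-1$ vanish. Then
\[
\|f-\zeta_h*f\|_{L^2}\lesssim h^L\gamma^{1/5}=\gamma^\nu .
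\]
For $|t-t'|\le3$ we have $\zeta_h*\psi_t=\zeta_h'*\psi=O(1/h)$, because $N$ is compact. By \eqref{point} we also have $\zeta_h*\psi_r=O(1)$ and $\partial_t\zeta_h*\psi_r=O(1/h)$ there. Hence there is a vector $z=O(1)$ with
\[
\|\psi_t(\cdot,1)\|_{L^2(|t-t'|\le3)}+\|\psi_r(\cdot,1)-z\|_{L^2(|t-t'|\le3)}\lesssim\gamma^\nu .
\]
Since $\psi_r$ is tangent at $\psi$, we may take $z$ tangent at $\psi(t',1)$. Let $Q$ be the static solution with $Q(1)=\psi(t',1)$ and $Q_r(1)=z$. As $\Pi(Q)$ is constant, $Q$ is defined for all $r>0$, and $r|Q_r|\lesssim1$.

{\it Step 4: comparison with $Q$.} Now let $\Delta$ denote the difference between the quantities for $\psi$ and for $Q$. By \eqref{sys} and \eqref{point},
\[
|\partial_s\Delta P|+|\partial_v\Delta M|\lesssim\frac{|\Delta P|+|\Delta M|+r^{-1/2}|\Delta\psi|}r+\frac{p+m}r+\frac{pm}{\sqrt r},
\]
and $\partial_r\Delta\psi=(\Delta P-\Delta M)/(2\sqrt r)$. Gronwall's inequality in $r$ gives, for $r\le1$,
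\[
\|(\Delta P,\Delta M,r^{-1/2}\Delta\psi)(\cdot,r)\|_{L^2(|t-t'|\le2+r)}\lesssim r^{-C}\gamma^\nu .
\]
Integrating the same equations along rays from $r=1$, we get $d_{[r_0,1]}(\psi(t),Q)\lesssim r_0^{-C}\gamma^\nu$ for $|t-t'|\le1$. Take $r_0=\gamma^{c_1}$ with $c_1$ small.
\end{proof}

\noindent{\it Proof of Proposition \ref{times}.}
Rescale so that $T=1$. We zoom in on one time for as long as Lemma \ref{slow} applies. When we meet a point which is not quiet, we move to its time and restart below it. This can happen only a bounded number of times.

Precisely, we construct times $t_i$, lengths $\tau_i\le\delta$ and exponents $\alpha_i\le\frac1{20}$ such that
\begin{itemize}
\item[(a)] $\mu([t_i-10\tau,t_i+10\tau])\le\tau^{10\alpha_i}$ for all $\tau\le\tau_i$;
\item[(b)] all points with $|t-t_i|\le5\tau_i$ and $\tau_i^{1+2\alpha_i}\le r\le\tau_i$ are quiet.
\end{itemize}
The exponents depend only on $i$, $N$, $J$ and $E$. We choose $\delta$ small enough for the first $2E/\varepsilon^2+2$ stages. Take $\tau_0=\delta$ and $\alpha_0=\frac1{20}$. The weak type inequality for the maximal function of $\mu$ gives $t_0\in[0.95,1.05]$ satisfying (a). For $T$ close to $t_\infty$, (b) follows from \eqref{selfsim}.

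Suppose stage $i$ is given, and write $\alpha=\alpha_i$. Let
\[
\Omega(\tau)=\{|t-t_i|\le5\tau,\ \tau^{1+\alpha}\le r\le\tau\}.
\]
Let $\tau_i^*$ be the infimum of those $\tau$ such that $\Omega(\tau')$ is quiet for all $\tau'\in[\tau,\tau_i]$. By (b), $\tau_i^*\le\tau_i/10$. For every $\tau\in(\tau_i^*,\tau_i]$, Lemma \ref{slow} applies with $t_*=t_i$ and $\gamma=\tau^\alpha$. If $\tau_i^*=0$ we stop, and put $\bar t=t_i$.

Otherwise, by continuity there is a point $(t_i',r_i')$ with
\[
|t_i'-t_i|\le5\tau_i^*,\qquad r_i'=(\tau_i^*)^{1+\alpha},\qquad\E(t_i';r_i'/2,2r_i')\ge\varepsilon^2 .
\]
Apply Lemma \ref{slow} with $\tau=10\tau_i^*$, $\gamma=\tau^\alpha$ and $t'=t_i'$. Here $\rho_i=\gamma\tau\in[10r_i',12r_i']$. For $|t-t_i'|\le\rho_i$, the solution is within $\gamma^{c_1}$ of a single static solution on $[\gamma^{c_1}\rho_i,\rho_i]$. In particular
\begin{equation}\label{persist}
\E(t;r_i'/2,2r_i')\ge\varepsilon^2/2\qquad\text{for }|t-t_i'|\le\rho_i .
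\end{equation}
The set of $r$ with $\E(t_i';r/2,2r)>\varepsilon^2/2$ is covered by $O(E/\varepsilon^2)$ dyadic intervals. So there is an interval
\[
[\gamma^{c_2}\tau_{i+1},\tau_{i+1}]\subset[4\gamma^{c_1}\rho_i,\ r_i'/4]
\]
which avoids this set, where $c_2\in(0,1)$ depends only on $N,J,E$. All radii in this interval are quiet for $|t-t_i'|\le\rho_i$.

By the maximal inequality, choose $t_{i+1}$ with $|t_{i+1}-t_i'|\le\rho_i/2$ such that, for $\tau'\le\rho_i$,
\[
\mu([t_{i+1}-10\tau',t_{i+1}+10\tau'])\lesssim\gamma^{10}\,\tau'/\rho_i\le\tau'^{\,5\alpha}.
\]
The last inequality uses $\rho_i\ge\tau^2$. Put $\alpha_{i+1}=c_2\alpha/8$. Then (a) holds at stage $i+1$. Since $\tau_{i+1}\ge\tau^2$, we have $\tau_{i+1}^{2\alpha_{i+1}}\ge\gamma^{c_2/2}$, and (b) holds as well.

We have $|t_{i+1}-t_i|\le6\tau_i^*\le0.6\,\tau_i$ and $\tau_{i+1}\le\rho_i/40$. It follows that for all $l>i$,
\[
|t_l-t_i'|\le\rho_i,\qquad|t_l-t_i|\le10\tau_i^* .
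\]
By \eqref{persist}, at time $t_l$ each of the disjoint intervals $[r_i'/2,2r_i']$, $i<l$, carries energy at least $\varepsilon^2/2$. So the construction stops at a stage $l\le2E/\varepsilon^2$, and $\bar t=t_l$.

Finally let $i\le l$ and $10\tau_i^*\le\tau\le\tau_i$, with $\tau>0$. Lemma \ref{slow}, with $t'=\bar t$, shows that $\psi(\bar t)$ is within $\tau^{c_1\alpha_i}$ of a static solution on
\[
[\tau^{1+\alpha_i+c_1\alpha_i},\ \tau^{1+\alpha_i}].
\]
The radii $r$ in this interval satisfy $r\ge\tau^2$, so the error is at most $r^{c_1\alpha_i/2}$. For $i<l$ we have $\tau_{i+1}^{1+\alpha_{i+1}}\ge8\gamma^{c_1}\rho_i$, so the intervals from consecutive stages overlap. Hence every $[r/8,r]$ with $r\le\delta^2$ lies in one of them. The proposition follows.\qed

\section{Appendix: linear estimates and the energies of harmonic spheres}

\subsection{A Liouville theorem}
\begin{lemma}\label{liouville}
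Let $w$ be a locally Lipschitz solution of \eqref{lin} on $\R\times(0,\infty)$ which satisfies \eqref{wbound}. If $\beta[w]=0$ for $r\ge1$, then $Dw=0$.
\end{lemma}

\begin{proof}
Diagonalizing $|J|$, we may assume that $w$ is scalar and that $|J|=k$ is an integer. For $g\in C_c^\infty(\R\setminus\{0\})$ and either Hankel function $\mathcal H$ of order $k$, the function
\[
\zeta(t,r)=\int e^{it\omega}g(\omega)\mathcal H(|\omega|r)\,d\omega
\]
solves \eqref{lin}. We can write $\zeta_r=\partial_t\zeta_1$, where $\zeta_1$ has the same form with $\mathcal H'$ in place of $\mathcal H$. By the asymptotics of Hankel functions, for $r\ge1$ and every $l$,
\[
|\zeta|+|\zeta_1|\lesssim_l r^{-1/2}\sum_\pm(1+|t\pm r|)^{-l}.
\]
The Wronskian
\[
\int r(w_r\zeta-w\zeta_r)\,dt=\int r(w_r\zeta+w_t\zeta_1)\,dt
\]
does not depend on $r$. By \eqref{wbound} it is $O(r^{-1/2})$, so it vanishes. The two Hankel functions span the solutions of Bessel's equation. Hence the Fourier transform of $w(\cdot,r)$ is supported at $\omega=0$, and $w=\sum_it^ic_i(r)$ is a polynomial in $t$.

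The coefficients satisfy $c_i''+c_i'/r-k^2c_i/r^2=(i+2)(i+1)c_{i+2}$. So they are finite combinations of terms $r^l(\log r)^{l'}$ with $l\in\mathbb Z$. Such a combination is constant if it is $O(\max(1,r^{-3/4}))$. We apply \eqref{wbound} on $|t|\le r$. It shows that $r^ic_i$ is constant, unless $k=i=0$, in which case $rc_0'$ is constant.

If $k\ge1$, then $w$ is a polynomial in $t/r$, and \eqref{lin} becomes Chebyshev's equation. So $w=cT_k(t/r)$, and
\[
\beta[w]=-2c\int_0^\pi\cos\varphi\;T_k'(\cos\varphi)\cos k\varphi\,d\varphi=-k\pi c .
\]
If $k=0$, then $w=c\log r+c'$ and $\beta[w]=\pi c$. In both cases $c=0$.
\end{proof}

\subsection{Estimates in the radial direction}
Let $L$ be a large integer depending on $J$, and let $0<\gamma\le r\le1$. For functions of $t$ define
\[
\|f\|_r=\|\varpi_r\hat f\|_{L^2},\qquad\varpi_r(\omega)=\min\big\{(r\lan)^L,\ (r\lan)^{1/4},\ (r/\gamma)^{1/4}\big\}.
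\]
Put $\mathcal K(f,h)=\|\min(1,h\lan)^L\hat f\|_{L^2}$. Summing over $h=2^{-j}r$, we have
\begin{equation}\label{dyadic}
\|f\|_r^2\approx\sum_{\gamma\le h\le r}(r/h)^{1/2}\,\mathcal K(f,h)^2 .
\end{equation}
Let $\mathfrak E$ be an extension operator from $I_r=[-2-r,2+r]$ to $\R$, given by higher order reflection, which is bounded on $L^2$, $H^L$ and $L^\infty$ uniformly in $r$.

\begin{lemma}\label{norms}
The following estimates hold uniformly in $\gamma$ and $r$.

{\rm(i)} Suppose that on $\R\times[\gamma,1]$,
\begin{equation}\label{sideways}
y_{tt}-y_{rr}-y_r/r-J^2y/r^2=r^{-1/2}F .
\end{equation}
Then $\mathcal X(r)=r^{1/2}\|y_t\|_r+r^{1/2}\|y_r\|_r+r^{-1/2}\|y\|_r$ satisfies
\[
\mathcal X(r)\lesssim r^{1/4}\mathcal X(1)+\int_r^1(r/r')^{1/4}\|F(\cdot,r')\|_{r'}\,dr' .
\]

{\rm(ii)} We have $\|\mathfrak E(f|_{I_r})\|_r\lesssim\|f\|_r$. For $\psi:I_r\to N$ and $f,g$ bounded by $b$ on $I_r$,
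\[
\|\mathfrak E[A(\psi)(f,g)]\|_r\lesssim b\,(\|\mathfrak Ef\|_r+\|\mathfrak Eg\|_r)+b^2(\|\mathfrak E\psi\|_r+r^L).
\]
\end{lemma}

\begin{proof}
(i) Let $z(r)$ be a component of $\hat y(\omega,r)$ when $F=0$, so that $z''+z'/r+(\omega^2-k^2/r^2)z=0$. Put $\mathfrak e=r|z'|^2+(r\omega^2+1/r)|z|^2$. Direct differentiation gives $r|\mathfrak e'|\le2C_0\mathfrak e$, with $C_0$ depending only on $k$. Where $r|\omega|\ge1$, $\mathfrak e$ is comparable to $|(\sqrt rz)'|^2+\omega^2r|z|^2$, whose logarithmic derivative is $O(1/(r^2|\omega|))$. Hence for $r\le r'\le1$,
\[
\mathfrak e(r)^{1/2}\lesssim\Gamma\,\mathfrak e(r')^{1/2},\qquad\Gamma=\Big(\frac{\min(1,r'\lan)}{\min(1,r\lan)}\Big)^{C_0}.
\]
Take $L\ge C_0+1$. Considering separately the cases $r\lan\ge1$, $r\lan\le1\le r'\lan$ and $r'\lan\le1$, one finds $\varpi_r\Gamma\le(r/r')^{1/4}\varpi_{r'}$. Now (i) follows from Plancherel's theorem and Duhamel's formula.

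(ii) The quantity $\mathcal K(f,h)$ is comparable to $\inf_{f_1}(\|f-f_1\|_{L^2}+h^L\|f_1\|_{H^L})$. With \eqref{dyadic}, this gives the first claim. The infimum is attained, up to a constant, by a smooth projection $f_1$ of $f$ to $|\omega|\lesssim1/h$, and $\|f_1\|_\infty\lesssim\|f\|_\infty$. Applying Moser's inequalities in $H^L$ to these projections, we get
\[
\mathcal K(fg,h)\lesssim\|f\|_\infty\mathcal K(g,h)+\|g\|_\infty\mathcal K(f,h),\qquad\mathcal K(A(f)-A(0),h)\le C(\|f\|_\infty)\,\mathcal K(f,h).
\]
Since $\|\mathfrak E1\|_r\lesssim r^L$, the second claim follows from \eqref{dyadic}.
\end{proof}

\subsection{The set of energies}
\begin{lemma}\label{sard}
The set of finite sums $\sum_j\E(Q_j)$ of energies of solitons has Lebesgue measure zero.
\end{lemma}

\begin{proof}
For a soliton $Q$, the map $e^{\theta J}Q(r)$ is harmonic on $\R^2\setminus\{0\}$ and has finite energy. By the removable singularity theorem \cite{SU} it extends to a smooth harmonic map $S^2\to N$, of energy $2\pi\E(Q)$.

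We use the Lyapunov--Schmidt reduction for the Dirichlet energy \cite[Chapter 3]{Simon}. It gives, for each smooth harmonic map, a $C^{2,\alpha}$ neighborhood and a $C^\infty$ function $f$ on a finite dimensional ball, such that the energy of every harmonic map in the neighborhood is a critical value of $f$. The smooth maps form a separable subset of $C^{2,\alpha}$, so countably many functions $f_i$ suffice. A sum of $K$ energies is then a critical value of one of the countably many functions $f_{i_1}(x_1)+\dots+f_{i_K}(x_K)$. The lemma follows from Sard's theorem.
\end{proof}

\end{document}
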